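# Soliton resolution and scattering for the defocusing cubic Schrödinger equation with a generic potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $i\partial_tu+\Delta u=Vu+|u|^2u$ on $\mathbb R^3$ with a Baire-generic Schwartz potential. We prove that every finite-energy solution is asymptotically the sum of a nonlinear bound state and a free wave, with an error tending to zero in $\dot H^1$. If $-\Delta+V$ has no negative eigenvalue, every solution scatters in $H^1$. No smallness, symmetry, repulsivity or non-trapping assumption is made. The main step is a Liouville theorem: generically, the only solutions that emit no radiation are standing waves.

## 1. Introduction

We study
$$i\partial_tu+\Delta u=F,\qquad F=(V+|u|^2)u,\qquad (t,x)\in\mathbb R\times\mathbb R^3. \tag{1.1}$$
Here $V$ lies in the space $\mathcal S$ of real Schwartz functions. A *solution* is an element of $C(\mathbb R;H^1)$ solving (1.1); it is bounded in $H^1$ by conservation of mass and energy. A *standing wave* is a solution $e^{i\omega t}Q(x)$ with $\omega\ge0$. We write $\mathcal Q_V$ for the set of such profiles $Q$, including $0$.

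### Previous results

**Scattering.** For $V=0$, all solutions scatter [GV]. Carles [Ca] and Hong [Ho] proved scattering when the attractive part $(x\cdot\nabla V)_+$ is small. Lafontaine [La] treated sums of two repulsive potentials with convex level surfaces, where trapping is unstable. Lafontaine and Shakarov [LS] treated strong trapping in related models by adding damping. To my knowledge, no large-data scattering result was known for (1.1) with a deep, stably trapping well, even for $V\ge0$.

**Soliton resolution.** When bound states exist, solutions are conjectured to resolve into a standing wave plus radiation. See Tao [T2], Weinstein [W, §8], and the conjecture for generic $U(1)$-invariant equations in [CKK]. The large-data results separate off radiation but do not identify what remains:

- Tao [T2] obtained a compact attractor for radial solutions in high dimensions.
- Tao [T1] and Liu–Soffer [LiS] obtained a weakly localized remainder for radial solutions in three dimensions. Soffer–Stewart [SS] did so in one dimension.
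- Hassell–Jia–Wu [HJW] proved conditional scattering in spacetime cones for a related non-radial equation.

The remainder has been identified for small solutions under a Fermi golden rule hypothesis ([CM], extending work of Soffer–Weinstein and Tsai–Yau), for radial solutions of small mass with one eigenvalue [N], and for Klein–Gordon models with a nonlinearity concentrated at a point [KK]. Comech [Co] showed that, for suitable nonlinearities, solutions with *compact* time spectrum are standing waves.

### The new result

Call a solution *non-radiative* if $e^{-it\Delta}u(t)\rightharpoonup0$ in $H^1$ both as $t\to+\infty$ and as $t\to-\infty$. Every solution with precompact orbit, such as a periodic or quasi-periodic one, is non-radiative.

**Theorem 1.** *Let $\mathcal X$ be either $\mathcal S$ or $\mathcal S_+=\{V\in\mathcal S:V\ge0\}$. There is a dense $G_\delta$ set $\mathcal G\subset\mathcal X$ such that the following hold for every $V\in\mathcal G$.*

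**(a)** *Every non-radiative solution is a standing wave.*

**(b)** *For every solution $u$ there are $u_\pm\in H^1$ and an $H^1$-bounded family $Q(t)\in\mathcal Q_V$ such that*
$$\|u(t)-Q(t)-e^{it\Delta}u_\pm\|_{\dot H^1}\to0\qquad(t\to\pm\infty).$$

**(c)** *If $-\Delta+V$ has no negative eigenvalue, in particular if $V\ge0$, then every solution satisfies $\|u(t)-e^{it\Delta}u_\pm\|_{H^1}\to0$ as $t\to\pm\infty$.*

The set $\mathcal G$ does not depend on the data. The error in (b) also tends to zero in $L^p$ for $2<p\le6$. In the presence of bound states, I do not prove that it tends to zero in $L^2$, or that $Q(t)$ selects a single phase orbit. The theorem does not decide whether a given potential belongs to $\mathcal G$.

### Method

Sections 2 and 3 show that non-radiative solutions decay and are holomorphic in $|x|$ in a wide sector. In Section 4 we add to $V$ a tiny perturbation of very high angular momentum $L$. We show that the nonlinearity cannot cancel the radiation this creates in the $L$-th spherical harmonic. Hence, generically, the time spectrum of a non-radiative solution lies in a half-line. Section 5 reduces the half-line to a point by studying the poles of $\bar u$ in complex time.

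The perturbation argument is in the spirit of Sigal's nonlinear Fermi golden rule [Si] and of "corners always scatter" [BPS]. The incoming/outgoing decomposition and the double Duhamel argument follow ideas of Enss and Tao [T1, T2]. Reducing the time spectrum in two stages is the strategy of [KK].

We use the standard $H^1$ theory of (1.1) and the Strichartz estimates, including the endpoint [Cz, KT]. In particular, solutions are unique in $L^\infty_tH^1$, and $\|u\|_{L^2(I;W^{1,6})}$ is bounded uniformly over unit intervals $I$.

## 2. Non-radiative solutions

For any solution, $F$ is bounded in $L^1\cap L^2$. By the dispersive estimate, the weak limits $u_\pm$ of $e^{-it\Delta}u(t)$ exist, and
$$u(t)=e^{it\Delta}u_\pm-i\int_{\pm\infty}^te^{i(t-s)\Delta}F(s)\,ds. \tag{2.1}$$
The integrals converge weakly in $H^1$, and the part $|t-s|>S$ is $O(S^{-1/2})$ in $L^\infty$.

Let $\mathcal N(V,E)$ be the set of solutions with $u_\pm=0$ and $\sup_t\|u(t)\|_{H^1}\le E$. Let $B_x$ be the unit ball centered at $x$.

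**Lemma 2.**

1. *If $V_n\to V$ in $\mathcal S$ and $u_n\in\mathcal N(V_n,E)$, then a subsequence converges in $C_{\rm loc}(\mathbb R;L^4_{\rm loc})$ to an element of $\mathcal N(V,E)$.*
2. *The same holds for $u_n=u(t_n+\cdot)$, if $u$ is any solution bounded by $E$ in $H^1$ and $|t_n|\to\infty$.*
3. *For every solution, $\delta_R:=\sup_{t,\,|x|\ge R-1}\|u(t)\|_{L^4(B_x)}\to0$ as $R\to\infty$. The convergence is uniform for $u\in\mathcal N(V,E)$ with $V$ in a bounded subset of $\mathcal S$.*

*Proof.* The sequences are bounded in $L^\infty H^1\cap W^{1,\infty}H^{-1}$, so they have locally convergent subsequences whose limits are solutions. Free $H^1$ waves tend to zero in $L^4$, and the tails in (2.1) are uniformly small. Thus the limits satisfy (2.1) with $u_\pm=0$.

If part 3 failed, the same argument applied to $u_n(t_n+\cdot,x_n+\cdot)$, with $|x_n|\to\infty$, would give a nonzero element of $\mathcal N(0,E)$. For a single solution we may assume here that $|t_n|\to\infty$, by continuity in $H^1$. But all solutions with $V=0$ scatter in $H^1$ [GV], so $\mathcal N(0,E)=\{0\}$. ∎

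### Incoming and outgoing waves

Fix $0<\epsilon\le1/10$ and a cutoff $\psi\in C_c^\infty$ equal to $1$ near $0$. Divide each shell $2^j\le|x|<2^{j+1}$, $j\ge0$, into pieces on which $|x/|x|-\mathbf e|\le1/10$, with $\mathbf e$ in a fixed finite set of unit vectors. For each $\mathbf e$, write $1=m_++m_-$, where $m_\pm$ is smooth on $\mathbb R^3\setminus\{0\}$, homogeneous of degree zero, and supported in $\{\pm\xi\cdot\mathbf e\ge-|\xi|/2\}$. On the corresponding piece set
$$\Pi_0f=\psi(2^{j(1-\epsilon)}D)f,\qquad \Pi_\pm f=m_\pm(D)\big(1-\psi(2^{j(1-\epsilon)}D)\big)f.$$
On $|x|<1$ use $j=0$ and any $\mathbf e$. These three operators sum to the identity. They are bounded on $L^p$, $1<p<\infty$, by the Mikhlin and maximal theorems. Bernstein's inequality gives
$$|\Pi_0\nabla^kf(x)|\le C\langle x\rangle^{-(1-\epsilon)(k+3/2)}\|f\|_2. \tag{2.2}$$

For $s>0$, let $K_s^\pm=\Pi_\pm e^{\mp is\Delta}$. Then
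$$\|K_s^\pm\|_{L^{4/3}\to L^4}\le Cs^{-3/4},\qquad \|K_s^\pm\|_{L^1\to L^\infty}\le Cs^{-3/2}, \tag{2.3}$$
$$|K_s^\pm(x,y)|\le C_n|x|^{-n}\langle s\rangle^{-2}\qquad(|x|\ge1,\ |y|\le|x|/10). \tag{2.4}$$
For the second bound in (2.3), scale to $s=1$ and decompose dyadically in frequency. The low frequencies are summable, and only boundedly many high-frequency pieces have a stationary phase. For (2.4), the phase gradient satisfies $|x-y\pm2s\xi|\ge c(|x|+s|\xi|)$. Hence the piece $|\xi|\sim M$ is $O(M^3(M|x|+sM^2)^{-n})$ for every $n$, and we sum over $M\gtrsim|x|^{-1+\epsilon}$.

Put
$$\mathcal KG(t)=i\int_0^\infty\big(K_s^+G(t+s)-K_s^-G(t-s)\big)\,ds.$$
Whenever $u$ is bounded in $H^k$, (2.1) gives
$$\nabla^ku=\Pi_0\nabla^ku+\sum_\pm\Pi_\pm e^{it\Delta}\nabla^ku_\pm+\mathcal K\nabla^kF. \tag{2.5}$$

For $a\ge0$ define
$$\|f\|_{Z_a}=\sup_x\langle x\rangle^a\|f\|_{L^4(B_x)},\qquad \|G\|_{\widetilde Z_a}=\sup_{\rho\ge0}\langle\rho\rangle^a\|G\|_{(L^1\cap L^{4/3})(|y|\ge\rho)}.$$
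To estimate $K_s^\pm G$ on $B_x$, use (2.3) for the sources in $|y|\ge(|x|-2)/10$ and (2.4) for the others. This gives
$$\|K_s^\pm G\|_{Z_a}\le C\min(s^{-3/4},s^{-3/2})\|G\|_{\widetilde Z_a}. \tag{2.6}$$

Let $\mathcal W_Rf=1_{|y|>R}(2|u|^2f+u^2\bar f)$. For a boundedly overlapping cover by unit balls, $\sum_B\|u\|_{L^4(B)}^2\le CE^2$. Hölder's inequality therefore gives
$$\|\mathcal W_Rf\|_{L^1(|y|\ge\rho)}\le C\langle\rho\rangle^{-a}\|f\|_{Z_a},\qquad \|\mathcal W_Rf\|_{L^{4/3}(|y|\ge\rho)}\le C\delta_R^{1/2}\langle\rho\rangle^{-a}\|f\|_{Z_a}.$$
The same splitting of the sources yields
$$\|K_s^\pm\mathcal W_R\|_{Z_a\to Z_a}\le C\min(\delta_R^{1/2}s^{-3/4},s^{-3/2})+CR^{-1}\langle s\rangle^{-2}. \tag{2.7}$$
The integral of the right side over $s>0$ tends to zero as $R\to\infty$.

**Proposition 3.** *Uniformly for $V$ in a bounded subset of $\mathcal S$ and $u\in\mathcal N(V,E)$,*
$$|\partial_t^j\nabla^ku(t,x)|\le C_{j,k}\langle x\rangle^{-5/4-2j-k}.$$

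*Proof.* **Boundedness.** The source $F$ is bounded in $L^2\cap W^{1,6/5}$, hence in the Bessel potential space $H^{7/8,24/19}$. Since $H^{7/8,24/5}\subset L^\infty$,
$$\|e^{is\Delta}F(t)\|_\infty\le C\min(|s|^{-7/8},|s|^{-3/2}).$$
Thus $u$ is bounded by (2.1). It follows that $\nabla F\in L^\infty\widetilde Z_0$, and (2.5) gives $\nabla u\in L^\infty Z_0$.

**Decay.** Write (2.5) as
$$(1-\mathcal K\mathcal W_R)\nabla^ku=\Pi_0\nabla^ku+\mathcal K(\nabla^kF-\mathcal W_R\nabla^ku). \tag{2.8}$$
Take $k=1$ and $a<5/2$. For small $\epsilon$, the right side is in $L^\infty Z_a$. For large $R$, the operator $\mathcal K\mathcal W_R$ is a contraction on both $L^\infty Z_0$ and $L^\infty Z_a$. So $\nabla u\in L^\infty Z_a$. Morrey's inequality, summed along a ray to infinity, gives $|u|\le C\langle x\rangle^{-b}$ for every $b<3/2$.

**Smoothness.** The tame product estimate, localized to unit balls, now gives $\|\langle x\rangle^{5/2}F\|_{H^\sigma}\le C_\sigma\|u\|_{H^\sigma}$ for $\sigma\ge1$. For a Littlewood–Paley projection $P_M$ with $M\ge1$, nonstationary phase on $|x|,|y|\le cM|s|$ gives
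$$\|\langle x\rangle^{-5/2}P_M^2e^{is\Delta}\langle x\rangle^{-5/2}\|_{L^2\to L^2}\le C\langle Ms\rangle^{-5/2}.$$
Pairing the future and past formulas in (2.1), we obtain
$$\|P_Mu(t)\|_{H^\sigma}^2\le C\int_0^\infty\!\!\int_0^\infty\langle M(s+s')\rangle^{-5/2}\,ds\,ds'\ \|u\|_{L^\infty H^\sigma}^2\le CM^{-2}\|u\|^2_{L^\infty H^\sigma}.$$
By iteration, $u$ is bounded in every $H^\sigma$.

**Higher derivatives.** We show by induction that $\nabla^ku\in L^\infty Z_a$ for all $a<k+3/2$. Apart from rapidly decreasing terms, $\nabla^kF-\mathcal W_R\nabla^ku$ consists of triple products of derivatives of order less than $k$. By induction, their $L^{4/3}(B_y)$ norms are $O(\langle y\rangle^{-b})$ for every $b<k+9/2$. They therefore lie in $L^\infty\widetilde Z_a$, and (2.8) closes the induction. Sobolev embedding and the equation give the stated bounds. ∎

In particular, the convergence in Lemma 2(1) is locally uniform on $\mathbb R^4$.

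## 3. Holomorphic extension in the radius

Fix a smooth even function $p$ with $0\le p\le5/4$ and $|sp'(s)|\le1/20$, equal to $0$ near $0$ and to $5/4$ near infinity. Set
$$\eta(s)=\exp\Big(-\int_0^{|s|}p(s')\,\frac{ds'}{s'}\Big).$$
Then $\eta(s)\asymp\langle s\rangle^{-5/4}$ and $|\eta'|\le C\eta$.

If $ig_t+g_{yy}=q(y)g+f$ with $q$ real, the local momentum identity gives, for real compactly supported $A(t,y)$,
$$\iint\Big[2A_y|g_y|^2-\big(\tfrac12A_{yyy}+Aq'\big)|g|^2+A_t\operatorname{Im}(\bar gg_y)+\operatorname{Re}\big(\bar f(2Ag_y+A_yg)\big)\Big]=0. \tag{3.1}$$
A Laplacian in additional variables does not change (3.1), provided we also integrate in those variables. We will use weights on $y>0$ for which $\iint Ay^{-3}(|g|^2+|yg_y|^2+|y^2f|^2)$ is finite. For these weights, (3.1) follows by removing cutoffs first in $t$ and then in $\log y$.

For $\alpha<\pi/2$, let
$$\Gamma_\alpha=\{z\mathbf e+x':\ z\ne0,\ |\arg z|\le\alpha,\ \mathbf e\in S^2,\ x'\in\mathbb R^3,\ x'\perp\mathbf e\}.$$
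On $\Gamma_\alpha$, the number $r=(x\cdot x)^{1/2}$ satisfies $|\arg r|\le\alpha$ and $|r|\asymp|x|$. Call a bounded family in $\mathcal S$ *admissible* if, for each $\alpha<\pi/2$, its members extend holomorphically near $\Gamma_\alpha$ and satisfy there the uniform bounds $|\nabla^jV|\le C_\alpha(1+|x|)^{-10}$, $j\le2$.

**Proposition 4.** *Fix an admissible family and $E$. There is $r_0\ge1$, and for each $0<\epsilon<1$ there are $\delta,C>0$, with the following property. For $V$ in the family, $u\in\mathcal N(V,E)$, $t\in\mathbb R$ and $\mathbf e\in S^2$, the function $r\mapsto u(t,r\mathbf e)$ extends holomorphically to*
$$D_\epsilon=\{|r|>r_0,\ |\arg r|<2\pi/5\}\cup\{\operatorname{dist}(r,[\epsilon,2r_0])<\delta\},$$
*and satisfies $|u|\le C/(1+|r|)$ there.*

*Proof.* Fix $a>0$ and write $x=(a+y)\mathbf e+x'$ with $y>0$. For a derivative $\partial^\alpha$ in $(t,x')$, let $n(\alpha)$ be its order with $\partial_t$ counted twice. Define
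$$[g]_{y,t_0}^2=\sum_{|\alpha|\le2}\iint|y^{n(\alpha)}\partial^\alpha g|^2\,\eta\Big(\frac{t-t_0}{y^2}\Big)\frac{dt}{y^2}\,dx',\qquad [g]_y=\sup_{t_0}[g]_{y,t_0}.$$
Rescaling $(t,x')$ and using that $H^2(\mathbb R^3)$ is an algebra, we find
$$y|g|\le C[g]_y,\qquad y^2[fgh]_{y,t_0}\le C[f]_{y,t_0}[g]_y[h]_y. \tag{3.2}$$
Set
$$X_k=\frac1{k!}\sup_{t_0}\Big(\int_0^\infty[y^k\partial_y^ku]_{y,t_0}^2\frac{dy}y\Big)^{1/2}\quad(k\ge1),\qquad M_k=\frac1{k!}\sup_y[y^k\partial_y^ku]_y\quad(k\ge0).$$
Proposition 3 gives $X_k,M_k\le C_k\langle a\rangle^{-1/4}$. The fundamental theorem of calculus in $\log y$ gives $M_k\le Ck(X_k+X_{k+1})$ for $k\ge1$.

Apply (3.1) with $q=0$, $g=\partial^\alpha\partial_y^ku$ and $A=y^{2\beta}\eta((t-t_0)/y^2)$, where $\beta=k+n(\alpha)$. We have
$$A_y\ge2\beta A/y,\qquad |A_{yyy}|\le(8\beta^3+C\beta^2)A/y^3,\qquad |A_t|\le CA/y^2.$$
In the norm of $L^2(Ay^{-3}\,dt\,dx)$, it follows that
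$$4\beta\|yg_y\|^2\le(4\beta^3+C\beta^2)\|g\|^2+C\|g\|\|yg_y\|+\|y^2f\|\big(2\|yg_y\|+C\beta\|g\|\big).$$
Hence
$$\|yg_y\|\le(\beta+C)\|g\|+C\beta^{-1}\|y^2f\|.$$
The coefficient $1$ in front of $\beta$ is what produces a wide sector.

Fix $\theta_1\in(\sin(2\pi/5),1)$. Apply Cauchy's estimate on discs of radius $\theta_1y$. It shows that the multiplier norm of $y^{j+2}\partial_y^jV/j!$ for $[\cdot]_{y,t_0}$ is bounded in $L^\infty\cap L^2(dy/y)$ by $v_j=C\theta_1^{-j}\langle a\rangle^{-1}$. Leibniz's rule and (3.2) now give
$$X_{k+1}\le\Big(1+\frac Ck\Big)X_k+\frac C{k^2}\Big(\sum_{\substack{k_1+k_2+k_3=k\\ k_1\ge k_2,k_3}}X_{k_1}M_{k_2}M_{k_3}+\sum_{j<k}v_jX_{k-j}+v_kM_0\Big).$$
For $\theta<\theta_1$, put $S_K=\sum_{k=1}^Kk\theta^kX_k$ and $v=\sum_j\theta^jv_j$. For $K\ge k_0\ge2$, summation gives
$$S_{K+1}\le S_{k_0}+\theta(1+C/k_0)S_K+C\theta\big[S_K(M_0+S_K/\theta)^2+v(S_K+M_0)\big].$$

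We use this twice.

- Fix $\theta\in(\sin(2\pi/5),\theta_1)$, choose $k_0$ with $\theta(1+C/k_0)<1$, and then take $a$ large. Induction gives $S_K\le C\langle a\rangle^{-1/4}$ for all $K$.
- Take $a=\epsilon/2$, $k_0=2$ and $\theta$ small. Induction gives $S_K\le C\theta$ for all $K$.

In both cases $|\partial_y^ku|\le Cy^{-1}k!(\theta y)^{-k}$. So $u$ extends, with bound $C/y$, to each disc $|r-a-y|<\theta'y$ with $\theta'<\theta$. The first family of discs covers the sector, and the second covers a neighborhood of $[\epsilon,2r_0]$. ∎

## 4. A perturbation that removes the radiating frequencies

Let $\mathcal T$ be the set of functions
$$\phi(t)=\int g(\tau)e^{i\tau t}\,d\tau,\qquad g\in C_c^\infty(0,\infty).$$
Call a bounded solution *one-sided* if $\int\phi(t)u(t,x)\,dt=0$ for all $\phi\in\mathcal T$ and all $x$. Equivalently, each $u(\cdot,x)$ belongs to the Hardy space $H^\infty$ of the upper half-plane.

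Let $\mathcal D$ be the set of potentials
$$P(x)e^{-\langle x\rangle}+c\,e^{-\log^2\langle x\rangle},$$
where $c>0$ and $P$ is a real polynomial. When $\mathcal X=\mathcal S_+$, we also require $P\ge0$.

The set $\mathcal D$ is dense in $\mathcal X$. Indeed, let $b>0$ and suppose a tempered distribution $T$ annihilates all $Pe^{-b\langle x\rangle}$. Then the Fourier transform of $Te^{-b\langle x\rangle}$ is analytic with zero Taylor series, so $T=0$. For $\mathcal S_+$, use $b=1/2$ and the density of squares of Schwartz functions in $\mathcal S_+$.

Each element of $\mathcal D$ is admissible and has only finitely many spherical harmonics.

**Proposition 5.** *Let $V_0\in\mathcal D$, $E>0$ and $\phi\in\mathcal T$. For each $0<\epsilon<1$ there is a sequence $V_L\to V_0$ in $\mathcal X$ such that*
$$\limsup_{L\to\infty}\ \sup_{u\in\mathcal N(V_L,E)}\Big|\int\phi(t)u(t,0)\,dt\Big|\le C\epsilon,$$
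*where $C$ does not depend on $\epsilon$.*

### 4.1. The perturbation

Give $S^2$ its probability measure. In this section $\|\cdot\|$ is the $L^2(S^2)$ norm, and $f_\ell$ is the component of $f$ of degree $\ell$. For large even $L$, choose a real spherical harmonic $Y_L$ of degree $L$ and norm $1$, and put
$$\lambda=\log L,\qquad R_1=\lambda^{2/3},\qquad R=\lambda^{3/4}.$$
Let $\nu$ be real, supported in $[R,2R]$, with $|\nu|_2:=\|\nu\|_{L^2(dr/r)}\le L$. Define
$$\chi(r)=\sqrt{L/\pi}\int e^{-L\log^2(r/\rho)}\nu(\rho)\frac{d\rho}\rho,\qquad W(r\mathbf e)=r^{-3}(R_1/r)^L\chi(r)Y_L(\mathbf e).$$

On a complex conic neighborhood of $\Gamma_\alpha$ we have $|Y_L(x/r)|\le C^L$ and $|\chi(r)|\le C^Le^{-Ld^2/2}$, where $d=|\log(|r|/R)|$. Therefore
$$|r^3W|\le(CR_1/R)^Le^{-Ld-Ld^2/4}. \tag{4.1}$$
By Cauchy's estimates, $W\to0$ in $\mathcal S$ as $L\to\infty$, uniformly in $\nu$. Also, the family of *all* the potentials $V_0+W$ is admissible. Finally, (4.1) implies $|W|\le ce^{-\log^2\langle x\rangle}$ on $\mathbb R^3$ for large $L$, so $V_0+W\in\mathcal X$.

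Let $V=V_0+W$ and $u\in\mathcal N(V,E)$. Constants below are independent of $L$, $\nu$ and $u$. The function $U=ru$ satisfies
$$i\partial_tU_\ell+\partial_r^2U_\ell-\frac{\ell(\ell+1)}{r^2}U_\ell=\frac{G_\ell}{r^2}, \tag{4.2}$$
where
$$G=N+r^2WU,\qquad N=N(U)=|U|^2U+r^2V_0U.$$

### 4.2. Decay of high spherical harmonics

The product $f_{\ell_1}g_{\ell_2}$ has degrees between $|\ell_1-\ell_2|$ and $\ell_1+\ell_2$. Also $\|f_\ell\|_\infty\le(2\ell+1)^{1/2}\|f_\ell\|$. Products are thus majorized by the operation
$$(a*b)_\ell=\sum_{|\ell_1-\ell_2|\le\ell\le\ell_1+\ell_2}\big(2\min(\ell_1,\ell_2)+1\big)^{1/2}a_{\ell_1}b_{\ell_2}.$$
For fixed $\ell_1,\ell_2$ there are $2\min(\ell_1,\ell_2)+1$ values of $\ell$. It follows that $*$ is bounded for the norm
$$\sum_\ell\langle\ell\rangle^2w^{\min(\ell,J)}|a_\ell|, \tag{4.3}$$
uniformly in $w\ge1$ and $0\le J\le\infty$. This remains true if $w$ and $a_\ell$ depend on a parameter and we take the supremum over that parameter inside the sum.

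Let $r_1\ge2r_0$ be a large constant, fixed below. For $\sigma=\log(r/r_1)\ge0$ define
$$\mu(\sigma)=(1-\lambda^{-1/2})e^{-3\sigma/4}+(\sigma+\lambda)^{-1/2},\qquad w(r)=e^\sigma\mu(\sigma)^{6/5},$$
and put $w=1$ for $r\le r_1$. The function $\mu$ is log-convex and satisfies
$$\mu(0)=1,\qquad 0<-\mu'/\mu\le3/4,\qquad \mu^3\le C|\mu'|.$$
Hence $w\ge1$ is nondecreasing, $w/r$ is nonincreasing, and
$$w(r)\ge c\,r(\lambda+\log r)^{-3/5}\quad(r\ge r_1),\qquad w(R)\le C\lambda^{3/20}. \tag{4.4}$$
Write $j(\ell)=\min(\ell,L/2)$.

**Lemma 6.** *For large $L$ there are numbers $y_\ell$ with $\sum\langle\ell\rangle^2y_\ell\le C$ such that*
$$\|U_\ell(t,r)\|\le y_\ell\,w(|r|)^{-j(\ell)}.$$
*This holds for real $r>0$, and for $|r|\ge r_1$, $|\arg r|\le\pi/4$.*

*Proof.* On the real axis, Proposition 3 gives $\|U_\ell\|\le C_n\langle\ell\rangle^{-n}\langle r\rangle^{-1/4}$. This settles $r\le r_1$. Combining it with Proposition 4 and the two-constants theorem on dyadic annular sectors, we find $c_0>0$ such that
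$$\|U_\ell(t,r)\|\le C_n\langle\ell\rangle^{-n}|r|^{-c_0}\qquad(|r|\ge2r_0,\ |\arg r|\le\pi/3). \tag{4.5}$$
In particular, the case $\ell=0$ is settled.

**Reduction to a heat equation.** Equation (4.2), integrated in time, continues analytically in $r$, with $\bar U$ replaced by $\overline{U(t,\bar r)}$. On the rays $r=se^{\pm i\pi/4}$ it becomes
$$\pm\partial_tU_\ell=\partial_s^2U_\ell-\ell(\ell+1)s^{-2}U_\ell-s^{-2}G_\ell.$$
Let $a_\ell(\sigma)$, $g_\ell(\sigma)$, $q_\ell(\sigma)$ be the suprema of $\|U_\ell\|$, $\|G_\ell\|$, $\|(r^2V)_\ell\|$ over $t$ and both rays, at $s=r_1e^\sigma$. Then $g\le(a*a)*a+q*a$.

The Green function of $-\partial_\sigma^2+\partial_\sigma+\ell(\ell+1)$ on $\mathbb R$ is positive and at most $e^{-\ell|\sigma|}$. The maximum principle therefore gives, for $\ell\ge1$,
$$a_\ell(\sigma)\le a_\ell(0)e^{-\ell\sigma}+T_\ell g_\ell(\sigma),\qquad T_\ell f(\sigma)=\int_0^\infty e^{-\ell|\sigma-\sigma'|}f(\sigma')\,d\sigma'. \tag{4.6}$$
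Here we apply the principle to the real parts of the components of $U_\ell$ along unit vectors. It applies to bounded solutions defined for all time because $(s^2+t_0\mp t)^{1/2}$ is a supersolution on $\{\pm t\le t_0\}$ that tends to infinity.

**Weighted bounds for $T_\ell$.** For $\ell\ge1$, the function $b_\ell=\mu w^{-j(\ell)}=e^{-j(\ell)\sigma}\mu^{1-6j(\ell)/5}$ is decreasing. For $\sigma'\le\sigma$,
$$e^{-\ell(\sigma-\sigma')}b_\ell(\sigma')\le b_\ell(\sigma)\big(\mu(\sigma)/\mu(\sigma')\big)^{1/5}.$$
Also $\int_0^\sigma\mu^{9/5}\le C\int_0^\sigma|\mu'|\mu^{-6/5}\le C\mu(\sigma)^{-1/5}$. Consequently, for each fixed $c>0$,
$$T_\ell(\mu^2b_\ell)+T_\ell(e^{-c\sigma}b_\ell)\le Cb_\ell, \tag{4.7}$$
with $C$ independent of $r_1$.

**Smallness.** Given $\delta>0$, choose $r_1$ large and then $L$ large. We claim that
$$a_0\le\delta e^{-c_0\sigma},\qquad \sum_\ell\langle\ell\rangle^2\sup_\sigma a_\ell\le\delta,\qquad \sum_\ell\langle\ell\rangle^2\sup_\sigma\big(e^\sigma w^{j(\ell)}q_\ell\big)\le\delta.$$
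The first two bounds follow from (4.5). In the third, $V_0$ contributes finitely many rapidly decreasing terms. By (4.1) and (4.4), the contribution of $W$ is at most
$$\big(Cw(R)^{1/2}R_1/R\big)^L\le\big(C\lambda^{3/40-1/12}\big)^L\to0.$$

**Iteration.** Keep $a_0$ fixed and let $a'=(a_\ell)_{\ell\ge1}$. Substituting the majorant for $g$ in (4.6) gives $a'\le\Psi(a')$, where $\Psi$ is an order-preserving map on nonnegative sequences. For small $\delta$, it is a contraction on a small ball containing $a'$, in the norm $\sum\langle\ell\rangle^2\sup_\sigma|f_\ell|$. Hence
$$a'\le\lim_n\Psi^n(a')=\lim_n\Psi^n(0).$$
In the stronger norm $|f|_b=\sum_{\ell\ge1}\langle\ell\rangle^2\sup_\sigma(f_\ell/b_\ell)$, (4.3) and (4.7) give
$$|\Psi(f)|_b\le C\delta(1+|f|_b^2)+C|f|_b^3.$$
Indeed, a product of three factors $f$ gains $\mu^2$. Every other cubic term contributing to $\ell\ge1$ contains both $a_0$ and $f$. For the potential terms we use $e^{-\sigma}\le e^{-\sigma/4}\mu$. Thus $|\Psi^n(0)|_b\le C\delta$ for all $n$, and so $|a'|_b\le C\delta$.

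**Filling the sector.** The function $-\log b_\ell$ is convex. So $\log\|U_\ell(t,r_1e^{\sigma+i\theta})\|-\log b_\ell(\sigma)$ is subharmonic on $\sigma>0$, $|\theta|<\pi/4$, and grows at most linearly. The Phragmén–Lindelöf principle, with (4.5) on the side $\sigma=0$, finishes the proof. ∎

### 4.3. The response to the perturbation

Put $k(\ell)=\min(\ell,L)$ and
$$m(r)=\frac r{R_1}\Big(1+\frac{r^{1/20}}{L^2}\Big)^{-15},\qquad \|f\|_*^2=\sum_{\ell>L/2}\iint m^{2k(\ell)}r^{-4}\eta(t/r^2)\|f_\ell\|^2\,dt\,dr.$$
For fixed $L$, $m$ grows like $r^{1/4}$. Hence Lemma 6 gives $\|U\|_*+\|G\|_*<\infty$. Cauchy's estimate gives the same for $r\partial_rU$.

**Lemma 7.** *For large $L$, $\ \|N\|_*\le C(1+|\nu|_2)/L$.*

*Proof.* **A linear estimate.** We first show that
$$\|U\|_*\le CL^{-1}\|G\|_*. \tag{4.8}$$
Fix $\ell>L/2$ and $k=k(\ell)$. Apply (3.1) to (4.2) with $A=m^{2k}r^{-1}\eta(t/r^2)$. Let a dot denote $r\partial_r$, and put $\vartheta=r^{1/20}/(L^2+r^{1/20})$. Then
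$$\gamma:=\frac{\dot A}{2A}=k\big(1-\tfrac34\vartheta\big)-\tfrac12+p(t/r^2)\asymp L.$$
Set $v=(2\gamma A)^{1/2}r^{-1}U_\ell$ and $f=(2\gamma A)^{1/2}r^{-1}G_\ell$. After integration by parts, the first two terms of (3.1) equal $\iint(2\|\dot v\|^2+\mathsf Q\|v\|^2)\,dt\,dr/r$, where
$$\mathsf Q=\frac{(\ell+\gamma)(\ell+1-\gamma)}\gamma+\dot\gamma+\tfrac12\big((r\partial_r)^2-r\partial_r\big)\log\gamma.$$
We have
$$\ell+1-\gamma\ge\tfrac14+\tfrac34k\vartheta,\qquad \dot\gamma\ge-\tfrac1{10}-\tfrac3{80}k\vartheta.$$
The last term of $\mathsf Q$ is $O((1+k\vartheta)/L)$. Thus $\mathsf Q\ge1/10$ for large $L$.

With respect to $dt\,dr/r$, the $A_t$ term of (3.1) is $O(\gamma^{-1}\|v\|\|\dot v\|)$. The source term is $O(\gamma^{-1}\|f\|(\|\dot v\|+\|v\|))$, because
$$(2\gamma A)^{1/2}r^{-1}(\dot U_\ell+\gamma U_\ell)=\dot v+\big(1-\dot\gamma/2\gamma\big)v.$$
Cauchy–Schwarz and summation in $\ell$ give (4.8).

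**The nonlinearity.** Next we show that
$$\|N\|_*\le C\|U\|_*+C2^{-L/2}. \tag{4.9}$$
Since $N$ is bounded, the region $m\le1/2$ contributes $O(2^{-L/2})$.

Where $m\ge1/2$, (4.4) gives $m/w\le C\lambda^{3/5-2/3}\to0$. So we may assume $w\ge4m$ there, and hence $w\ge\max(m,1/m)$. Split $U=U^{\rm lo}+U^{\rm hi}$, where $U^{\rm lo}$ contains the degrees $\ell\le L/2$. By Lemma 6 and (4.3) with $J=\infty$,
$$\sum_\ell w^\ell\|N(U^{\rm lo})_\ell\|\le C.$$
For $\ell>L/2$ we have $m^{k(\ell)}\le2^{-L}w^\ell$. So $N(U^{\rm lo})$ contributes $O(2^{-L})$.

The difference $N(U)-N(U^{\rm lo})$ has the form $B^{(1)}U^{\rm hi}+B^{(2)}\overline{U^{\rm hi}}$. By Lemma 6 and (4.3),
$$\sum_n\langle n\rangle^2w^{j(n)}\|B^{(i)}_n\|\le C.$$
Multiplication by $B_n^{(i)}$ couples degrees $\ell,\ell'>L/2$ only if $|\ell-\ell'|\le n$, and then $|k(\ell)-k(\ell')|\le j(n)$. Its operator norm for the weights $m^{k(\ell)}$ is therefore at most $(2n+1)^{3/2}w^{j(n)}\|B_n^{(i)}\|$. Summing in $n$ proves (4.9).

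**The source.** We have $r^2WU=(R_1/r)^L\chi Y_Lu$, and $u$ is bounded. For $r\ge R_1$ we have $m^{k(\ell)}(R_1/r)^L\le1$. Also $|\chi|_2\le|\nu|_2$. The region $r\le R_1$ contributes $o(1)$ by (4.1). Hence
$$\|r^2WU\|_*\le C(1+|\nu|_2).$$
Combine this with (4.8) and (4.9), and absorb the term $CL^{-1}\|U\|_*$. ∎

### 4.4. The radiation in degree $L$

Define
$$h(t,r)=\int_{S^2}u(t,r\mathbf e)Y_L(\mathbf e)^2\,d\mathbf e,\qquad f_u(r)=\int\phi(t)h(t,r)\,dt.$$

**Lemma 8.** *For large $L$, $\ \big|\int f_u\,\nu\,dr/r\big|\le CL^{-1/4}(1+|\nu|_2)$.*

*Proof.* Let $p_L(s)=c_L(1-s^2)_+^L$ have integral $1$, and put $\Lambda(y)=\int e^{iys}p_L(s)\,ds$. By Poisson's formula, $y^L\Lambda(y)$ is a multiple of the spherical Bessel function of order $L$. We have
$$|\Lambda-1|+|y\Lambda'|\le\frac{Cy^2}L,\qquad |\Lambda|+|y\Lambda'|\le C\min\Big\{\frac1{1+y^2/L},\Big(\frac{CL}y\Big)^L\Big\}. \tag{4.10}$$
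The first bound holds because $p_L$ is even with variance $1/(2L+3)$. For the second, note that $y\Lambda'$ is the transform of $-(sp_L)'$. The derivatives of orders $0$, $2$ and $L$ of $p_L$ and of $(sp_L)'$ have total masses $O(1)$, $O(L)$ and $O((CL)^L)$, respectively.

Let $g$ be the function defining $\phi$, and put $\phi_r(t)=\int g(\tau)e^{i\tau t}\Lambda(r\sqrt\tau)\,d\tau$. By (4.10) and Plancherel's theorem,
$$\|\phi_r-\phi\|_{L^1}\le Cr^2/L,\qquad \|\langle t\rangle\phi_r\|_{L^2}\le C\min\{(1+r^2/L)^{-1},(CL/r)^L\}. \tag{4.11}$$

The function $r^L\overline{\phi_r(t)}Y_L$ is a free wave with Schwartz data. Since $u_\pm=0$, it is orthogonal to $F=r^{-3}G$ in spacetime. This says that
$$\iint\phi_r\,\chi\,h\,dt\frac{dr}r=-\iint(r/R_1)^L\phi_r\,\langle N,Y_L\rangle\,dt\frac{dr}r. \tag{4.12}$$

Proposition 3 gives $|rf_u'|\le C$. By the definition of $\chi$ and (4.11), the left side of (4.12) equals
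$$\int f_u\,\nu\,\frac{dr}r+O\big(|\nu|_2(L^{-1/2}+R^2/L)\big).$$

On the right side, the region $r\le1$ contributes $O(R_1^{-L})$. For $r\ge L^3$, Lemma 6 gives $\|N_L\|\le Cw^{-L/2}\le Cr^{-9L/20}$. So this region contributes at most $(CL)^LL^{-27L/20}$.

For $1\le r\le L^3$ we have $(r/R_1)^L\le Cm^L$ and $\langle t\rangle^{-2}\le C\eta(t/r^2)$. By Cauchy–Schwarz and (4.11), this region contributes at most
$$C\|N\|_*\Big(\int_0^\infty\frac{r^3}{(1+r^2/L)^2}\frac{dr}r\Big)^{1/2}\le CL^{3/4}\|N\|_*.$$
Lemma 7 completes the proof. ∎

### 4.5. Proof of Proposition 5

Let $D=D_\epsilon$ be the domain given by Proposition 4 for the whole family $\{V_0+W\}$. It does not depend on $L$ or $\nu$. The functions $f_u$ are holomorphic on $D$ and bounded there by a constant $C_\epsilon$. Also $f_u(0)=\int\phi(t)u(t,0)\,dt$, and $|f_u(\epsilon)-f_u(0)|\le C\epsilon$ with $C$ independent of $\epsilon$.

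The harmonic measure of $[R,2R]$ in $D\setminus[R,2R]$, seen from $\epsilon$, is at least $cR^{-5/4}$. To see this, write $r=r_0e^{\sigma+i\theta}$, compare with $\sinh(5\sigma/4)\cos(5\theta/4)$ on the half-strip $|\theta|<2\pi/5$, and use a fixed Harnack chain to reach $\epsilon$.

If $f$ is holomorphic on $D$ with $|f|\le1$, then $|rf'|\le C$ on $[R,2R]$. So $\sup_{[R,2R]}|f|\le C\|f\|_{L^2([R,2R],dr/r)}^{2/3}$. The two-constants theorem now gives, for every bounded holomorphic $f$ on $D$,
$$|f(\epsilon)|\le\frac{\epsilon}{C_\epsilon}\sup_D|f|+e^{C'_\epsilon R^{5/4}}\|f\|_{L^2([R,2R],dr/r)}.$$
By the Hahn–Banach theorem there is $\nu$ supported in $[R,2R]$, independent of $f$, such that
$$\Big|f(\epsilon)-\int f\nu\frac{dr}r\Big|\le\frac{\epsilon}{C_\epsilon}\sup_D|f|,\qquad |\nu|_2\le e^{C'_\epsilon\lambda^{15/16}}=L^{o(1)}.$$
Since $D$ is symmetric under conjugation, we may replace $\nu$ by its real part.

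Take $V_L=V_0+W$ with this $\nu$. Lemma 8 gives $|f_u(0)|\le C\epsilon+L^{-1/4+o(1)}$, uniformly for $u\in\mathcal N(V_L,E)$. ∎

## 5. One-sided solutions are standing waves

**Proposition 9.** *If $V\in\mathcal D$ and $u\in\mathcal N(V,E)$ is one-sided, then $u$ is a standing wave.*

*Proof.* Assume $u\ne0$.

**Step 1: continuation in all variables.** We use a high-frequency contraction, in the spirit of [HR]. Write spacetime frequencies as $e^{i(\omega t+\xi\cdot x)}$. Both $u$ and $F$ have spectrum in $\{\omega\ge0\}$, where the symbol $\omega+|\xi|^2$ vanishes only at the origin.

Take a cutoff $\psi(\omega,\xi)$ equal to $1$ near $0$. Extend $-(1-\psi)/(\omega+|\xi|^2)$ from a neighborhood of $\{\omega\ge0\}$ to a smooth symbol that is parabolically homogeneous of degree $-2$ at infinity. Its kernel is integrable, by dyadic decomposition. Parabolic rescaling by $M$ gives
$$u=u_M+k_M*(Vu+u^2\bar u),\qquad \|k_M\|_{L^1(\mathbb R^4)}=CM^{-2},$$
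where $u_M$ is bounded and has compact spectrum.

Regard this equation and its conjugate as a system for two independent unknowns in $C_b(\mathbb R^4)$. Translate the given functions $u_M$, $\bar u_M$, $V$ by a small $z\in\mathbb C^4$. For large $M$, the system is a contraction near $(u,\bar u)$ that depends holomorphically on $z$. For small real $z$, its fixed point is the translate of $(u,\bar u)$. Thus $u$ and $\bar u$ extend to bounded holomorphic functions $u$ and $v$ on
$$\{|\operatorname{Im}t|<\delta\}\times\Omega,\qquad \Omega=\{x\in\mathbb C^3:|\operatorname{Im}x|<\delta\}.$$

One-sidedness persists for $x\in\Omega$ by analytic continuation. So $u$ extends holomorphically to $\{\operatorname{Im}t>-\delta\}\times\Omega$. The formula $v=(iu_t+\Delta u-Vu)/u^2$ extends $v$ meromorphically to the same domain, and
$$\frac{iu_t+\Delta u}u=V+uv=\frac{-iv_t+\Delta v}v. \tag{5.1}$$

**Step 2: poles are characteristic.** The polar set $\mathcal Z$ of $v$ is either empty or a complex hypersurface contained in $\{\operatorname{Im}t\ge\delta\}$. Its fibers over $\Omega$ are therefore discrete. By Weierstrass preparation, it is locally a finite branched cover of $\Omega$.

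Near a generic point of a branch $t=T(x)$, write
$$u=(t-T)^au_0,\qquad v=(t-T)^{-b}v_0,$$
with $a\ge0$, $b\ge1$ and $u_0v_0\ne0$. The coefficients of $(t-T)^{-2}$ in the two outer members of (5.1) give
$$a(a-1)\,\nabla T\cdot\nabla T=b(b+1)\,\nabla T\cdot\nabla T.$$
Suppose $\nabla T\cdot\nabla T\not\equiv0$. Then $a=b+1$. But $uv$ has a double pole, so $b-a=2$, a contradiction. Hence
$$\nabla T\cdot\nabla T=0\quad\text{on every branch}. \tag{5.2}$$
Moreover, no branch is constant. If one were, the residues in (5.1) would give $a=b$, while $uv$ would have a simple pole.

**Step 3: there are no poles over real $x$.** Suppose there is one. Choose $M$ large enough that
$$\Phi(x)=\max\Big\{-M,\ \max_{(t,x)\in\mathcal Z}\big(-\log|t+i|\big)\Big\}$$
is not identically $-M$ on $\mathbb R^3$. By Weierstrass preparation, $\Phi$ is continuous and plurisubharmonic on $\Omega$, and $-M\le\Phi\le0$. Locally, off a proper analytic set, it is the maximum of $-M$ and finitely many functions $\operatorname{Re}f$. Here $f=-\log(T+i)$ satisfies $\nabla f\cdot\nabla f=0$ by (5.2).

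We claim that $\Phi$ is constant on $\mathbb R^3$. Otherwise, after a translation, there are $\rho>0$ and a real point $x_1$ such that $\Phi(x_1)$ exceeds the maximum of $\Phi$ on the real ball $|x|\le\rho$. Put
$$h(x)=\epsilon\log\big(1+\log(|x|/\rho)\big).$$
For small $\epsilon$, the maximum of $\Phi-h$ over real $|x|\ge\rho$ is attained at a point $x_*$ with $|x_*|>\rho$ and $\Phi(x_*)>-M$. At that point $\nabla h\ne0$. The trace of $\nabla^2h$ on any plane containing $\nabla h$ is
$$h_{rr}+h_r/r<0. \tag{5.3}$$

To avoid branch points, we use the following consequence of the Alexandrov–Bakelman–Pucci estimate [CC, Theorem 3.2].

> Let $\Psi$ be continuous on a closed ball, with $\Delta\Psi\ge-C$, and suppose its maximum exceeds its maximum on the boundary. Then for each $\epsilon'>0$, the set of interior points that maximize $\Psi-\ell$ for some linear function $\ell$ with $|\nabla\ell|\le\epsilon'$ has positive measure.

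This follows by applying that theorem to $c-\Psi$, with $c$ just below $\max\Psi$.

Apply this on shrinking balls about $x_*$ in $\mathbb C^3=\mathbb R^6$ to
$$\Psi(x+iy)=\Phi(x+iy)-h(x)-|x-x_*|^4-A|y|^2,$$
with $A$ large depending on the ball. We obtain maximum points $z_n\to x_*$ off the branch locus. Let $f_n$ be a branch attaining $\Phi$ at $z_n$. Differentiating in the real directions gives
$$\operatorname{Re}\nabla f_n(z_n)=\nabla h(x_*)+o(1),\qquad \operatorname{Re}\nabla^2f_n(z_n)\le\nabla^2h(x_*)+o(1).$$

Since $\nabla f_n\cdot\nabla f_n=0$, we can write $\nabla f_n(z_n)=c_n(\mathbf e_1+i\mathbf e_2)$, with $c_n>0$ and $\mathbf e_1,\mathbf e_2$ real and orthonormal. Differentiating the same identity gives $\nabla^2f_n(z_n)(\mathbf e_1+i\mathbf e_2)=0$. Pairing with $\mathbf e_1-i\mathbf e_2$ shows that $\nabla^2f_n(z_n)$ has zero trace on the plane spanned by $\mathbf e_1,\mathbf e_2$. Along a subsequence these planes converge to a plane containing $\nabla h(x_*)$, on which $\nabla^2h(x_*)$ has nonnegative trace. This contradicts (5.3) and proves the claim.

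So $\Phi$ equals a constant greater than $-M$ on $\mathbb R^3$. Some branch $f$ then has constant real part on a real open set. There $\nabla f$ is purely imaginary and $\nabla f\cdot\nabla f=0$, so $\nabla f=0$. This gives a constant branch, contrary to Step 2.

**Step 4: a single frequency.** Let $\omega_*\ge0$ be the infimum of the union of the time spectra of $u(\cdot,x)$, $x\in\mathbb R^3$. Put $\tilde u=e^{-i\omega_*t}u$ and $\tilde v=e^{i\omega_*t}v$. For each real $x$, the function $\tilde u$ belongs to $H^\infty$. By the equation, so does $\tilde u^2\tilde v$.

By analyticity in $x$, for each $n$ the spectrum of $\tilde u(\cdot,x)$ meets $[0,1/n]$ for all $x$ in a dense open set. So its infimum is $0$ for a dense set of $x$. For such $x$, the inner factor of $\tilde u$ is a Blaschke product: it has no exponential factor, and it has no singular factor because $\tilde u$ is analytic across $\mathbb R$.

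By Step 3, the quotient $\tilde v=(\tilde u^2\tilde v)/\tilde u^2$ has no poles. It therefore belongs to the Smirnov class. Since it is bounded on $\mathbb R$, it belongs to $H^\infty$ [Ga, Chapter II]. Thus both $\tilde u$ and its conjugate are boundary values of $H^\infty$ functions, and $\tilde u$ is constant in $t$. By continuity, this holds for all $x$. ∎

## 6. Proof of Theorem 1

### Part (a)

For $E,n\in\mathbb N$, $\phi\in\mathcal T$ and $x_0\in\mathbb R^3$, consider the set of $V\in\mathcal X$ such that
$$\Big|\int\phi(t)u(t,x_0)\,dt\Big|<\frac1n\quad\text{for all }u\in\mathcal N(V,E).$$
It is open by Lemma 2 and Proposition 3. It is dense by Proposition 5 and the translation invariance of $\mathcal X$. Intersect these sets over $E$, $n$ and countable dense families of $\phi$ and $x_0$. By Baire's theorem we obtain a dense set $\mathcal G_1$ of potentials for which every non-radiative solution is one-sided.

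Give $C(\mathbb R^4)$ a metric for locally uniform convergence. The set $\mathcal M$ of functions $e^{i\omega t}Q(x)$, with $\omega\ge0$ and $Q$ continuous, is closed. The sets
$$O_{E,n}=\{V\in\mathcal X:\operatorname{dist}(u,\mathcal M)<1/n\text{ for all }u\in\mathcal N(V,E)\}$$
are open, again by compactness.

They are also dense. Let $V_0\in\mathcal D$, and choose $V_k\in\mathcal G_1$ tending to $V_0$. Suppose infinitely many $V_k$ lie outside $O_{E,n}$. Then compactness gives a one-sided $u\in\mathcal N(V_0,E)$ with $\operatorname{dist}(u,\mathcal M)\ge1/n$. This contradicts Proposition 9.

Finally, let $O$ be the set of $V$ for which zero is neither an eigenvalue nor a resonance of $-\Delta+V$. Equivalently, $1+(-\Delta)^{-1}V$ is invertible on $\langle x\rangle L^2$. This set is open. It is dense because $(-\Delta)^{-1}V$ is compact, so that $sV\in O$ for all $s>0$ outside a discrete set.

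Take $\mathcal G=O\cap\bigcap_{E,n}O_{E,n}$. Part (a) follows.

### Part (b)

Let $t_n\to+\infty$; the other time direction is the same. By Lemma 2(2) and part (a), a subsequence of $u(t_n)$ converges weakly to some $Q\in\mathcal Q_V$ with $\|Q\|_{H^1}\le\sup_t\|u(t)\|_{H^1}$. It therefore suffices to show that
$$z(t)=\nabla u(t)-e^{it\Delta}\nabla u_+=i\int_0^\infty e^{-is\Delta}\nabla F(t+s)\,ds$$
is precompact in $L^2$ along $t_n$.

Write $L^2_{\rm ul}$ for the supremum of the $L^2$ norms over unit time intervals. Since $\|u\|_\infty^2\le C\|u\|_6\|\nabla u\|_6$, we have $\nabla F\in L^2_{\rm ul}L^2\cap L^\infty L^1$. By Lemma 2(3), $\|u(t)\|_{L^4(|x|>R)}\to0$ as $R\to\infty$, uniformly in $t$.

**Local compactness.** In the integral defining $z$, the part $s<\delta$ is $O(\delta^{1/2})$ in $L^2$. The part $s>1/\delta$ is $O(\delta^{1/2})$ in $L^\infty$. For the remaining $s$, the sources in $|y|>R$ are small in $L^1$ when $R$ is large, and the sources in $|y|\le R$ give a bounded family in $C^1_{\rm loc}$. So $\{z(t)\}$ is precompact in $L^2_{\rm loc}$.

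**Tightness.** Take $\epsilon=1/10$ in Section 2. Write $g=\nabla u$ and $\nabla F=\mathcal W_Rg+G_0$. Then $G_0\in L^2_{\rm ul}\widetilde Z_a$ for every $a$, and $g\in L^2_{\rm ul}Z_0$. By (2.2), (2.5), (2.6) and the Strichartz estimates,
$$(1-\mathcal K\mathcal W_R)g\in L^2L^6+L^2_{\rm ul}Z_{9/4}.$$
For large $R$, (2.7) shows that $\mathcal K\mathcal W_R$ is a contraction on $L^2_{\rm ul}Z_0$ and on $L^2_{\rm ul}Z_{9/4}$. It is also a contraction on $L^2L^6$, by the endpoint Strichartz estimate and the smallness of $\|u\|_{L^\infty L^3(|x|>R)}$. The Neumann series gives
$$g=g_1+g_2,\qquad g_1\in L^2L^6,\quad g_2\in L^2_{\rm ul}Z_{9/4}.$$

Define
$$h(t)=e^{it\Delta}\nabla u_++i\int_t^\infty e^{i(t-s)\Delta}\mathcal W_Rg_1(s)\,ds.$$
Since $\mathcal W_Rg_1\in L^2L^{6/5}$, the function $h$ scatters in $L^2$ in both time directions, and $\|h(t)-e^{it\Delta}\nabla u_+\|_2\to0$ as $t\to+\infty$.

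The function $g-h$ has source $G_2=G_0+\mathcal W_Rg_2\in L^2_{\rm ul}\widetilde Z_{9/4}$. Its weak asymptotic states are $0$ in the future and some $f_-\in L^2$ in the past. As in (2.5),
$$g-h=\Pi_0g+\mathcal KG_2-\Pi_0h+\Pi_-e^{it\Delta}f_-.$$

The first two terms are $O(\langle x\rangle^{-9/4})$ in $L^2(B_x)$, uniformly in $t$. For $\Pi_0g$ this is (2.2). For $\mathcal KG_2$, use (2.6) when $s\ge1$. When $s\le1$, use the Strichartz estimate with source in $L^{8/5}L^{4/3}$ on $|y|\ge(|x|-2)/10$, and (2.4) elsewhere. Since $9/2>3$, these two terms are uniformly tight in $L^2$.

The last two terms tend to zero in $L^2$ as $t\to+\infty$. Indeed, $\Pi_0e^{it\Delta}f\to0$ and $\Pi_-e^{it\Delta}f\to0$ for every $f\in L^2$. This follows by nonstationary phase when $\hat f\in C_c^\infty(\mathbb R^3\setminus\{0\})$, and then by density. Hence $z(t_n)$ is tight, which proves (b).

### Part (c)

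Let $H=-\Delta+V\ge0$. A standing wave satisfies
$$\langle HQ,Q\rangle+\|Q\|_4^4+\omega\|Q\|_2^2=0,$$
so $\mathcal Q_V=\{0\}$. By (b), $\|u(t)\|_3\to0$ as $|t|\to\infty$.

The operator $H$ has no eigenvalues and, since $V\in O$, no zero resonance. Thus $\|e^{-itH}\|_{L^1\to L^\infty}\le C|t|^{-3/2}$ [Go], and the endpoint Strichartz estimates hold for $H$ [KT]. On any interval $[T,T']$ they give
$$\|u\|_{L^2L^6}\le C+C\|u\|_{L^\infty L^3}^2\|u\|_{L^2L^6},$$
$$\|\nabla u\|_{L^2L^6}\le C+C\|\nabla V\|_{3/2}\|u\|_{L^2L^6}+C\|u\|_{L^\infty L^3}^2\|\nabla u\|_{L^2L^6}.$$
Taking $T$ large and letting $T'\to\infty$, we get $u\in L^2([T,\infty);W^{1,6})$. Therefore $F\in L^2([T,\infty);W^{1,6/5})$. The free Strichartz estimates now show that $e^{-it\Delta}u(t)$ converges in $H^1$ as $t\to+\infty$. Negative times are treated in the same way. ∎
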